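\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Cone deformations along a typical geodesic]{Deformations of hyperbolic cone-structures along a typical closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K32; Secondary 37D40}

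\begin{abstract}
Let $M$ be a closed orientable hyperbolic $3$-manifold. Thurston asked whether the cone angle along a simple closed geodesic of $M$ can be decreased from $2\pi$ to $0$. We prove that, in every $M$, the geodesics for which this is possible have density zero, and we determine where the deformation stops. For a typical closed geodesic of length $\ell$, it ends at an angle $2\pi-\e$ with $\e$ of exact order $\ell^{-5/2}$. The length of the singularity stays bounded and there is no collapse: the deformation ends because the singular knot runs into itself.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed orientable hyperbolic $3$-manifold and $\gamma$ a simple closed geodesic in $M$. A \emph{hyperbolic cone structure} on $(M,\gamma)$ with cone angle $\alpha$ is a metric on $M$ which is hyperbolic on $M-\gamma$ and has the form $d\varrho^2+\sinh^2\!\varrho\,d\vartheta^2+\cosh^2\!\varrho\,dz^2$ around $\gamma$, with $\vartheta$ taken modulo $\alpha$. The metric of $M$ is such a structure, with $\alpha=2\pi$. The complete hyperbolic structure of $M-\gamma$ plays the role of the angle $0$. The following question of Thurston motivates Barreto's papers \cite{Bar,Bar2}.

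\begin{problem}\label{Q}
Are these two structures joined by a path of hyperbolic cone structures on $(M,\gamma)$, parametrized by the cone angle $\alpha\in[0,2\pi]$?
\end{problem}

Hodgson and Kerckhoff proved that the path can always be started, in a unique way \cite{HK1}, and that it reaches the angle $0$ when $\gamma$ has length less than $0.111$ \cite{HK2}. Kojima \cite{Koj} proved that it reaches $0$ as soon as it reaches $\pi$. Barreto \cite{Bar} showed that it cannot collapse while the length of the singularity stays bounded. In the other direction, Yoshida \cite{Yos} found a link in a thickened torus whose components collide while cone angles decrease.

The purpose of this paper is to describe the deformation for almost every geodesic, in every $M$. All closed geodesics will be primitive. Almost all of them are simple, by recent work of Luo and Markovi\'c \cite{LM} (see also \cite{HY}).

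\begin{definition}
The \emph{maximal deformation} of $(M,\gamma)$ is the longest continuous path $M_\e$, $0\le\e<\e(\gamma)$, of hyperbolic cone structures on $(M,\gamma)$ such that $M_0=M$ and $M_\e$ has cone angle $2\pi-\e$.
\end{definition}

A positive answer to Question \ref{Q} requires $\e(\gamma)=2\pi$. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a closed orientable hyperbolic $3$-manifold and let $\beta>0$. There is $A\ge1$ such that, for all large $L$, a proportion at least $1-\beta$ of the closed geodesics $\gamma$ of length $\ell\le L$ are simple and satisfy:
\begin{enumerate}
\item[i.] $A^{-1}\ell^{-5/2}\le\e(\gamma)\le A\,\ell^{-5/2}$;
\item[ii.] along the maximal deformation the singularity has length at most $2\ell$, the volume is at most $2\vol M$, and there is no collapse;
\item[iii.] the normal injectivity radius of $\gamma$ in $M_\e$ has lower limit $0$ as $\e\to\e(\gamma)$.
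\end{enumerate}
\end{theorem}

As in \cite{Bar}, absence of collapse means that $M_\e-\gamma$ contains an embedded hyperbolic ball of radius independent of $\e$. The normal injectivity radius is the radius of the largest embedded open tube around $\gamma$.

\begin{corollary}\label{cor}
In every closed orientable hyperbolic $3$-manifold $M$ there is a set of simple closed geodesics $\gamma$, of density one among all closed geodesics, for which Question \ref{Q} has a negative answer. For these geodesics, the path of cone structures on $(M,\gamma)$ issued from the complete structure of $M-\gamma$ does not reach the angle $2\pi$.
\end{corollary}

The exponent arises as follows. The closest strands of a typical geodesic are at distance about $\ell^{-2}$. Removing an angle $\e$ along $\gamma$ changes the holonomy by about $\e\ell$. Since $\gamma$ is nearly equidistributed, the leading part of this change acts like a homothety, which does not bring strands together. What remains is a fluctuation of size $\e\sqrt\ell$, and it closes a gap when $\e\sqrt{\ell}\approx\ell^{-2}$. To show that the fluctuation does move the strands, we use an identity for four coplanar lines. It is related to the impossibility of weaving four straight lines alternately \cite{PPW}.

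\section{Cone structures and the geodesic flow}

Write $M=\Gamma\backslash\HH$, where $\Gamma\subset G=PSL_2(\mathbb C)$. Unless otherwise indicated, the constants $c,C>0$ and those implicit in $O(\cdot)$ depend only on $M$. Cone structures are taken up to isotopy, with the usual topology (see \cite{CHK}), for which the holonomy and the normal injectivity radius vary continuously.

\begin{theorem}[Hodgson--Kerckhoff]\label{HK}
\begin{enumerate}
\item[i.] The cone structures on $(M,\gamma)$ with angle in $(0,2\pi]$ are locally smoothly parametrized by the cone angle \cite[Theorem 4.8]{HK1}. In particular, a path parametrized by the angle is determined by its origin.
\item[ii.] If along a smooth path of cone structures the angle has a positive limit, the volume is bounded above and the normal injectivity radius is bounded below, then the path converges to a cone structure on $(M,\gamma)$ \cite[Theorem 1.2]{HK2}.
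\end{enumerate}
\end{theorem}

We view $\g=\mathfrak{sl}_2(\mathbb C)$ as the space of Killing fields of $\HH$, extended to the sphere at infinity, and put $\langle X,Y\rangle=-2\operatorname{tr}XY$. For $u\in T_a\HH$, let $X_u$ be the infinitesimal rotation fixing $a$ with angular velocity $u$. Every element of $\g$ can be written $X_u+iX_w$; its value at $a$ is $\pm w$, and its \emph{norm at $a$} is $(|u|^2+|w|^2)^{1/2}$. Quantities attached to a figure of bounded diameter are always measured at a point of that figure.

If $u$ is a unit vector, $X_u$ depends only on the oriented line $\lambda$ that it spans. We denote it by $X_\lambda$ and identify it with $\lambda$. If two lines have distance $d$ and signed angle $\psi$, then $\langle X_\lambda,X_\mu\rangle=\cosh(d+i\psi)$. We set
\[
\gap(\lambda,\mu)=\im\langle X_\lambda,X_\mu\rangle=\sinh d\,\sin\psi .
\]
This smooth function changes sign when the lines pass through each other.

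Let $\phi_t$ be the geodesic flow on $T^1M$, let $m$ be the Liouville probability measure, and let $\pi u$ be the foot of $u$. The norm $\|f\|_{\rm Lip}$ is the sum of the supremum norm and the Lipschitz constant.

\begin{theorem}\label{dyn}
\begin{enumerate}
\item[i.] The number of oriented closed geodesics of length at most $L$ is asymptotic to $e^{2L}/2L$ \cite{Mar}.
\item[ii.] For every $k$ there are $c_k,C_k>0$ such that
\[
\Big|\int\prod_{i=1}^k f_i\circ\phi_{t_i}\,dm-\prod_{i=1}^k\int f_i\,dm\Big|\le C_k\,e^{-c_k\min_{i\ne j}|t_i-t_j|}\prod_{i=1}^k\|f_i\|_{\rm Lip}.
\]
\item[iii.] If a smooth function $F$ has mean zero and is not a coboundary, then $L^{-1/2}\int_0^LF\circ\phi_t\,dt$ converges in law, under $m$, to a nondegenerate Gaussian \cite{Rat}.
\end{enumerate}
\end{theorem}

Item (ii) is \cite[Theorem 1.1]{BEG}, where Sobolev norms are used; the Lipschitz form follows by mollifying at an exponentially small scale. We need a version in which only one time gap is large.

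\begin{lemma}\label{mix}
Let $\Phi$ be a function on $(T^1M)^k$, and let $t_1\le\dots\le t_k$ satisfy $t_{j+1}-t_j\ge\tau$. Let $v,v'$ be independent with law $m$. The expectation of $\Phi(\phi_{t_1}v,\dots,\phi_{t_k}v)$ changes by at most $C_ke^{-c_k\tau}\|\Phi\|_{\rm Lip}$ when $v$ is replaced by $v'$ in the last $k-j$ arguments.
\end{lemma}

\begin{proof}
Suppose first that $\Phi=f_1\otimes\dots\otimes f_k$, and fix a small $b>0$. For some $T\in\{\tau,b\tau,\dots,b^k\tau\}$, no difference $t_{i+1}-t_i$ lies in $(bT,T)$. Cut the times into clusters at the differences which are at least $T$. The product over a cluster is a translate of a function of norm at most $C_ke^{kbT}\prod\|f_i\|_{\rm Lip}$. By Theorem \ref{dyn}(ii), both expectations equal the product of the means of the clusters, up to $C_ke^{(k^2b-c_k)T}\prod\|f_i\|_{\rm Lip}$. This suffices if $b$ is small. A general $\Phi$ is approximated within $C_kh\|\Phi\|_{\rm Lip}$ by a sum of $O(h^{-5k})$ products, using a partition of unity of mesh $h$. Take $h=e^{-c\tau}$ with $c$ small.
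\end{proof}

\section{Random closed geodesics}

In this section $L$ is large, and $\gamma$ is chosen uniformly in the set $\mathcal G_L$ of oriented closed geodesics of length $\ell\in(L-1,L]$. Its \emph{lifts} are oriented lines of $\HH$, and $\Lambda$ denotes their union. A ball of bounded radius meets $O(\ell)$ lifts. Let $w\in T^1M$ be the tangent vector of $\gamma$ at a uniformly chosen point. The first lemma is a form of the usual comparison between closed orbits and Bowen balls.

\begin{lemma}\label{transfer}
There is a random vector $v$, whose law is at most $Cm$, such that suitable lifts satisfy $d(\phi_tv,\phi_tw)\le Ce^{-\min(t,L-t)}$ for $0\le t\le L$.
\end{lemma}

\begin{proof}
Let $a_t$ be the diagonal subgroup which induces the flow, and let $n^-(z),n^+(z)$ be the contracted and expanded unipotent subgroups. Lift $w$ to a frame $h\in G$. Let $v$ be the vector defined by $h\,n^-(z)n^+(e^{-L}z')$, with $z,z'$ independent and uniform in the unit disc. The distance estimate is immediate.

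For a fixed line, the coordinates $(t,z,z'')\mapsto h\,a_tn^-(z)n^+(z'')$ on $T^1\HH$ are injective, and Liouville measure is a constant multiple of $dt\,dz\,dz''$. So each lift of each $\gamma\in\mathcal G_L$ contributes at most $Ce^{2L}/(L|\mathcal G_L|)\le C$ to the density of $v$. If a lift contributes at $\tilde v\in T^1\HH$, the positive generator of its stabilizer moves $\pi\tilde v$ to within bounded distance of $\pi\phi_L\tilde v$. Only boundedly many elements of $\Gamma$ do so, and the element determines the lift.
\end{proof}

In particular, if $f$ is bounded and $\|f\|_{\rm Lip}=O(L)$, then
\begin{equation}\label{shadow}
\int_\gamma f=\int_0^Lf(\phi_tv)\,dt+O(\log L).
\end{equation}
Suppose that a smooth function $F$ has nonzero integral over some closed geodesic. Then either its mean is nonzero and the ergodic theorem applies, or Theorem \ref{dyn}(iii) applies. In both cases
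\begin{equation}\label{clt}
\lim_{\kappa\to0}\ \limsup_{L\to\infty}\ \mathbb P\Big(\Big|\int_\gamma F\Big|\le\kappa\sqrt\ell\Big)=0 .
\end{equation}

\subsection{Intersections with triangles}

For a geodesic triangle $\Delta=(a,b,c)$, possibly degenerate, let $|\Delta|$ be the length of its shortest side. If $\partial\Delta$ misses $\Lambda$, put
\[
J(\Delta)=\sum_{\lambda\subset\Lambda}\lk(\partial\Delta,\lambda)\,X_\lambda\in\g .
\]
For a function $q$ of oriented segments, write $dq(\Delta)=q(a,b)+q(b,c)+q(c,a)$.

In the hyperboloid model, the $\g$-valued form $x\wedge dx$ assigns to a vector the infinitesimal translation along it. Its differential $dx\wedge dx$ assigns to an orthonormal pair twice the rotation in their plane. Let $p(a,b)$ be the integral over $[a,b]$ of the real multiple of $x\wedge dx$ for which Stokes' formula reads
\begin{equation}\label{p}
dp(\Delta)=\frac1{3\vol M}\int_\Delta X_n\,dA ,
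\end{equation}
where $n$ is the unit normal. Note that $p(a,b)$ is an infinitesimal translation along the line $ab$, of size $O(d(a,b))$.

\begin{lemma}\label{disc}
For every $\beta>0$ there is $K\geq 1$ such that, for large $L$ and with probability at least $1-\beta$,
\[
|J(\Delta)-\ell\,dp(\Delta)|\le K\sqrt\ell\,(|\Delta|+1/\ell)^{1/10}
\]
for all triangles of diameter at most $1$ whose boundary misses $\Lambda$.
\end{lemma}

\begin{proof}
Put $Sf=\int_\gamma f-\ell\int f\,dm$. Call $f$ \emph{tame} if $|f|\le C$, $\|f\|_{\rm Lip}\le CL$, and for every $h\in(0,1)$ there is $f_h$ with $|f_h|\le C$, $\|f_h\|_{\rm Lip}\le C/h$ and $\|f-f_h\|_{L^1}\le Ch$. We claim that, for even $k$,
\begin{equation}\label{moment}
\|Sf\|_{L^k(\mathbb P)}\le C_k\sqrt L\,b^{1/4}\qquad\text{if $f$ is tame, }\ \|f\|_{L^1}\le Cb,\quad 1/L\le b\le1 .
\end{equation}
We use the induction of \cite{DL}. Let $\bar f=f-\int f\,dm$, and let $A_k$ be the integral of $|\int\prod_i\bar f\circ\phi_{t_i}\,dm|$ over $0\le t_1\le\dots\le t_k\le L$. Split each product at its largest time gap $\tau$. The covariance of the two halves is at most $C_kb$. It is also at most $C_ke^{-c_k\tau}$, by Lemma \ref{mix} applied to $f_h$ with $h$ exponentially small. Hence it is at most $C_k\sqrt b\,e^{-c_k\tau/2}$. The tuples with largest gap at most $\tau$ have measure at most $L\tau^{k-1}$, so
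\[
A_k\le\sum_{j=1}^{k-1}A_jA_{k-j}+C_kL\sqrt b .
\]
As $A_1=0$ and $L\sqrt b\ge1$, we get $A_k\le C_k(L\sqrt b)^{k/2}$. Lemma \ref{transfer} and \eqref{shadow} now give \eqref{moment}.

By equivariance we may let the vertices of $\Delta$ range over a fixed ball. For $u\in T^1\HH$ let $I_u$ be the unit segment issued from $u$. Put $f_\Delta(u)=\pm X_u$ if $I_u$ crosses $\Delta$ transversally, with the sign of the intersection, and $f_\Delta(u)=0$ otherwise. Let $z_\Delta(u)$ be the smaller of $d(I_u,\partial\Delta)$ and $d(\partial I_u,\Delta)$. This function is Lipschitz in $(u,\Delta)$, and $\{z_\Delta\le h\}$ has measure $O(h)$ for $h\le 1$. Define
\[
f_{\Delta,h}=\min(1,z_\Delta/h)\,f_\Delta,\qquad f'_\Delta=f_{\Delta,1/L},\qquad n_\Delta=\max(0,1-Lz_\Delta).
\]
We sum these functions over $\Gamma$ and keep the same names on $T^1M$. The functions $f'_\Delta$ and $n_\Delta$ are tame: for $h>1/L$ use $f_{\Delta,h}$ and $0$ as approximations.

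We have $\int_\gamma f_\Delta=J(\Delta)$. Since the mean of $(u\cdot n)X_u$ over the unit sphere is $X_n/3$, we also have $\int f_\Delta\,dm=dp(\Delta)$. From $|f_\Delta-f'_\Delta|\le Cn_\Delta$ and $\int n_\Delta\,dm\le C/L$ we obtain
\begin{equation}\label{sandwich}
|J(\Delta)-\ell\,dp(\Delta)|\le|Sf'_\Delta|+C|Sn_\Delta|+C .
\end{equation}

Let $\Delta,\Delta'$ have corresponding vertices at distance at most $d\le1$. If $d\ge1/L$, then \eqref{moment} bounds the $L^k$ norm of $S(f'_\Delta-f'_{\Delta'})$ by $C_k\sqrt L\,d^{1/4}$. If $d\le1/L$, this norm is at most $C_k\min(L^{1/4},L^2d)$. In both cases it is at most $C_k\sqrt L\,d^{1/7}$. The same holds for $n_\Delta$.

There are nine parameters. Kolmogorov's continuity criterion with $k=400$ shows that the H\"older seminorms of exponent $1/10$ of $\Delta\mapsto Sf'_\Delta$ and $\Delta\mapsto Sn_\Delta$ have expectation $O(\sqrt L)$. Every $\Delta$ is within $|\Delta|$ of a degenerate triangle, for which $f'=0$. Moreover, by \eqref{moment}, the maximum of $|Sn_\Delta|$ over a $1/L$-net has expectation $O(L^{1/4+9/400})=O(L^{2/5})$. The lemma follows from \eqref{sandwich} and Markov's inequality.
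\end{proof}

\subsection{Crossings}

We shall use the three scales
\[
r=\ell^{-1.45},\qquad s=\ell^{-1.1},\qquad\theta=\ell^{-0.3},\qquad\text{so that } r=o(s\theta).
\]
A \emph{crossing} is a pair of distinct lifts at distance at most $100r$. Its \emph{position} is the pair of their unit tangent vectors at the feet of the common perpendicular. We say that $\gamma$ is \emph{sparse} if it is simple, no ball of radius $100s$ meets three lifts, and every crossing has $|\sin\psi|\ge\theta$.

Put $\tau=(\log L)^2$ and let $\iota$ be the injectivity radius of $M$. For time gaps at least $\tau$ and functions of norm $L^{O(1)}$, the error in Lemma \ref{mix} is smaller than every power of $L$, and we shall neglect it. For shorter gaps we use the following bound, valid for $x,y\in M$ and $h<\iota/2$:
\begin{equation}\label{return}
\int_{T^1_xM}\big|\{t:\ \iota\le|t|\le2\tau,\ d(\pi\phi_tu,y)\le h\}\big|\,du\le Ch^3\tau .
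\end{equation}
Indeed, in polar coordinates, a lift of $B(y,h)$ at distance $R$ from a fixed lift of $x$ contributes $O(h^3e^{-2R})$, and $O(e^{2R})$ lifts have distance in $[R,R+1]$.

\begin{lemma}\label{sparse}
The probability that $\gamma$ is sparse tends to $1$. For fixed $\kappa>0$, the probability that some crossing has $|\gap|\le\kappa\ell^{-2}$ is at most $C\kappa+o(1)$.
\end{lemma}

\begin{proof}
Two or three lifts passing within $O(s)$ of a point correspond to two or three times on the orbit of $w$, which differ by at least $2\iota-O(s)$. Given $\gamma$ and such a configuration, these times lie in $[2\tau,L-2\tau]$ with probability at least $1/2$. The orbit of $v$ then contains the same configuration up to $O(e^{-\tau})$. So it suffices to bound the probabilities for a Liouville-random orbit.

Suppose that two of the times differ by at most $\tau$. Then the pairs $(t,t')$ with $\iota\le|t-t'|\le2\tau$ at which the orbit is $O(s)$-close to itself cover an area at least $s^2$. By \eqref{return} the expected area is $O(Ls^3\tau)$. This event has probability $O(Ls\tau)=o(1)$.

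For separated times we argue in the same way, using Lemma \ref{mix}. Three lifts meeting a ball of radius $100s$ produce a set of triples of times of volume at least $cs^3$, while the expected volume is $O(L^3s^6)$. The probability is $O(L^3s^3)=o(1)$. Two lifts with distance at most $h$ and $|\sin\psi|\le b$, where $L^{-3}\le h\le b$, produce an area at least $ch^2$, while the expected area is $O(L^2h^3b^2)$. The probability is
\[
O(L^2hb^2).
\]
For $h=100r$ and $b=\theta$ this is $o(1)$. Taking $h=2\kappa\ell^{-2}/b$ and summing over dyadic $b\in[\theta,1]$ gives the second assertion. Letting $\kappa\to0$ shows that $\gamma$ is simple with probability tending to $1$.
\end{proof}

A \emph{cross} is a pair of linearly independent unit vectors at one point of $\HH$.

\begin{lemma}\label{many}
Let $\mathcal C$ be a compact set of crosses and let $\rho,\beta>0$. There is $K'$ such that, for large $L$, the following holds with probability at least $1-\beta$. For every $\mathbf c\in\mathcal C$ and each sign $\sigma$, some crossing has position within $\rho$ of $\mathbf c$ and satisfies $0<\sigma\gap\le K'\ell^{-2}$.
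\end{lemma}

\begin{proof}
By compactness it suffices to treat one $\mathbf c$ and one $\sigma$. Constants in this proof may depend on $\mathbf c$ and $\rho$. Let $\chi\ge0$ be a Lipschitz function, positive at $\mathbf c$, supported in a very small neighborhood which we embed in $(T^1M)^2$. Put $h=K''L^{-2}$, with $K''$ large and fixed, and
\[
b(u,u')=h^{-2}\chi(u,u')\,\Big(1-\frac{d(\pi u,\pi u')}h\Big)_+\Big(\frac{\sigma\gap(u,u')}h-\frac1L\Big)_+ .
\]
To first order in the distance between the feet, $\gap(u,u')=\pm\det(u,u',\pi u'-\pi u)$. Hence $b\le Ch^{-2}$ and $ch\le\iint b\le Ch$, and the integral of $b$ in either variable alone is $O(h)$. For $v$ of law $m$, let
\[
N=\int_{L/5}^{2L/5}\!\int_{3L/5}^{4L/5}b(\phi_tv,\phi_{t'}v)\,dt'\,dt .
\]
By Lemma \ref{mix}, $\mathbb EN\ge cK''$.

The variance of $N$ is an integral over two pairs of times $(t_1,t_1')$, $(t_2,t_2')$. The region where both $|t_1-t_2|$ and $|t_1'-t_2'|$ exceed $\tau$ is negligible. The region where exactly one does contributes $O(L^3\tau h^2)=o(1)$. The rest contributes at most
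\[
o(1)+L^2\iint b(u,u')\iint_{|t|,|t'|\le\tau}b(\phi_tu,\phi_{t'}u')\,dt\,dt'\,dm(u)\,dm(u').
\]
If $|t|,|t'|\le\iota$, transversality forces $|t|,|t'|\le Ch$, so this part is $O(L^2h)$. If $|t'|\ge\iota$, bound each factor by $Ch^{-2}$ times the indicator that its feet are $h$-close, and apply \eqref{return} to the direction of $u'$. This gives $O(L^2h^2\tau^2)=o(1)$. The case $|t|\ge\iota$ is symmetric.

Thus the variance is at most $CK''+o(1)$, and $m(N=0)\le C/K''+o(1)$. The same bound holds for the vector $v$ of Lemma \ref{transfer}. If $N>0$, then $\gamma$ has two lifts near $\mathbf c$ with $0<\sigma\gap\le Ch$, because the shadowing error $O(e^{-L/5})$ is $o(h/L)$. These lifts are uniformly transverse, so they form a crossing with position near $\mathbf c$.
\end{proof}

\section{Deformations along a long geodesic}

In this section $\gamma$ is sparse and $\ell$ is large. We consider parameters
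\[
0\le\e<\e_*=\min\big(\e(\gamma),\ell^{-2.48}\big),\qquad\text{and put}\quad\eta=\e\ell .
\]
Note that $\eta=o(r)$. The first part of the section is deterministic, and its constants do not depend on $\gamma$. The second part contains the proof of Theorem \ref{main}.

\subsection{Preliminary results}

\subsubsection{The holonomy}

A point of $\HH-\Lambda$ is \emph{generic} if it lies on no plane containing two lifts. A segment is generic if it has length less than $1$, has generic ends and misses $\Lambda$. A triangle is generic if its sides are. A loop made of $n$ generic segments can be contracted across a number of generic triangles which depends only on $n$: nearly bisect its sides, then move the vertices by small generic steps towards a common point.

A \emph{cochain} is a bounded, antisymmetric, $\Gamma$-equivariant function $q$ from generic segments to $\g$. We write $\|q\|$ and $\|dq\|$ for the supremum norms, and extend $q$ additively to polygonal paths. A bounded equivariant function $f$ of generic points gives the cochain $df(a,b)=f(b)-f(a)$.

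Fix a finite presentation of $\Gamma$, with generating set $\mathcal S$, and a complement $H\subset\g^{\mathcal S}$ to the space of coboundaries $(\Ad_gY-Y)_{g\in\mathcal S}$. Choose a generic point $o$ in a fixed unit ball, and paths $\omega_g$ from $o$ to $go$ for $g\in\mathcal S$. For each generic $a$ choose equivariantly a path $\nu_a$ from $\Gamma o$ to $a$, constant if $a\in\Gamma o$. All these paths are taken to have $O(1)$ generic segments.

\begin{lemma}\label{weil}
Every cochain satisfies
\[
\|q\|\le C\Big(\|dq\|+\sup_a|q(\nu_a)|+\operatorname{dist}\big((q(\omega_g))_{g\in\mathcal S},H\big)\Big).
\]
Moreover $\|q+df\|\le C\|dq\|$ for a suitable $f$.
\end{lemma}

\begin{proof}
Each relator defines a loop made of translates of the paths $\omega_g^{\pm1}$. The values of $q$ on these loops are $O(\|dq\|)$. They are the image of $(q(\omega_g))_g$ under a fixed linear map, whose kernel is the space of cocycles. By Weil's theorem $H^1(\Gamma;\g)=0$ \cite{Wei}, so this map is injective on $H$. This bounds the $q(\omega_g)$. Any generic segment $[a,b]$ is closed up by $\nu_a$, $\nu_b$ and $O(1)$ translates of the $\omega_g^{\pm1}$, which gives the inequality.

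For the last assertion, choose $f(o)$ so that $((q+df)(\omega_g))_g\in H$, and then $f(a)$ so that $(q+df)(\nu_a)=0$.
\end{proof}

Let $\hol_\e:\pi_1(M-\gamma,o)\to G$ be the holonomy of $M_\e$, where $\hol_0$ is the projection onto $\Gamma$. For a path $\omega$ in $\HH-\Lambda$ from $go$ to $g'o$, put
\[
P(\omega)=g\,\hol_\e([\omega])\,g'^{-1}.
\]
For a path between generic points $a$ and $b$, put $P(\omega)=P(\nu_a\omega\nu_b^{-1})$. Then $P$ is multiplicative, equivariant and homotopy invariant, and $P=1$ when $\e=0$.

Let $\omega$ go from a generic point to a point of a lift $\lambda$, and miss $\Lambda$ otherwise. Developing along $\omega$ sends $\lambda$ to an oriented line $X(\omega)$, and the meridian with tail $\omega$ has $P=\exp(-\e X(\omega))$. We have $X(\omega'\omega)=\Ad_{P(\omega')}X(\omega)$, and $X(\omega)$ is invariant under homotopies in which the end slides along $\lambda$.

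The set $\{(\exp(Z_g)g)_g:Z\in H\}$ is a local slice for conjugation in $G^{\mathcal S}$. So, as long as the $P(\omega_g)$ stay near $1$, we can conjugate $\hol_\e$ continuously to have $(\log P(\omega_g))_g\in H$.

\begin{lemma}\label{holo}
This normalization persists for all $\e<\e_*$. The cochain $q(a,b)=\log P([a,b])$ satisfies
\[
\|q\|=O(\eta),\qquad dq=-\e J+O(\eta^2).
\]
Moreover $X([a,y])=X_\lambda+O(\eta)$ whenever $y\in\lambda$, $d(a,y)<1$ and the left side is defined.
\end{lemma}

\begin{proof}
Let $\delta(\e)$ be the supremum of $\|q\|$ and of all the $|X([a,y])-X_\lambda|$. Modulo $\Gamma$ only finitely many homotopy classes of paths are involved, since the polygonal paths in question form semialgebraic families in the Klein model. So $\delta$ is continuous, and $\delta(0)=0$. Assume that $\delta$ is less than a small constant.

Let $\Delta=(a,b,c)$ be generic. Moving $b$ and $c$ slightly does not change $P(\partial\Delta)$. Since $a$ is generic, we may therefore suppose that $\Delta$ meets $\Lambda$ transversally at points $y_j$, no two of which are aligned with $a$. There are $O(\ell)$ of them and, in a suitable order,
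\[
P([a,b])P([b,c])P([c,a])=\prod_j\exp\big(\mp\e X([a,y_j])\big).
\]
Hence
\begin{equation}\label{dq}
dq=-\e J+O((\delta+\eta)^2).
\end{equation}
Since $P(\nu_a)=1$ and $(\log P(\omega_g))_g\in H$, the last two terms in Lemma \ref{weil} are $O(\delta^2)$. Therefore $\|q\|\le C(\eta+\delta^2)$.

Now let $y\in\lambda$. Use the upper half-space model in which $\lambda$ runs from $\infty$ to $0$ and $y$ has height $1$. Let $y_k\in\lambda$ have height $e^{-k/2}$. Choose points $a_k$ very near $y_k$, spanning generic segments inside a tube around $\lambda$ which meets no other lift. Let $z_k\in\mathbb C$ be the forward endpoint of $X([a_k,y_k])$. Then $z_k=O(\delta e^{-k/2})$, and
\[
z_k=P([a_k,a_{k+1}])\,z_{k+1}=z_{k+1}+q(a_k,a_{k+1})(0)+O(\delta^2e^{-k/2}),
\]
where Killing fields are evaluated on the sphere at infinity. Summing,
\begin{equation}\label{endpoint}
z_0=\sum_{k\ge0}q(a_k,a_{k+1})(0)+O(\delta^2).
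\end{equation}
The $k$-th term is $O(e^{-k/2}\|q\|)$. The backward endpoint is treated in the same way. Given $[a,y]$, take $a_0$ on this segment. We obtain $|X([a,y])-X_\lambda|\le C(\|q\|+\delta^2)$.

Thus $\delta\le C(\eta+\delta^2)$. By continuity $\delta\le2C\eta$ for all $\e<\e_*$, and \eqref{dq} finishes the proof.
\end{proof}

For a crossing $(\lambda,\mu)$, develop $M_\e$ along its common perpendicular, starting from a generic point very near the midpoint. This gives two lines $\lambda_\e,\mu_\e$, which are $O(\eta)$-close to $\lambda,\mu$. Put $\gap_\e=\gap(\lambda_\e,\mu_\e)$. Since $\eta=o(\theta^2)$, the sine of their angle is at least $\theta/2$ in absolute value, so
\begin{equation}\label{gapdist}
\tfrac\theta2\,d(\lambda_\e,\mu_\e)\le|\gap_\e|\le2\,d(\lambda_\e,\mu_\e).
\end{equation}

\subsubsection{Recovering the metric}

The error $\eta$ can be much larger than the smallest gaps, so the holonomy estimates do not immediately describe $M_\e$. Let $d_\e$ be the minimum of $d(\lambda_\e,\mu_\e)$ over all crossings, and let $R_\e$ be the normal injectivity radius of $\gamma$ in $M_\e$.

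\begin{proposition}\label{real}
For $\e<\e_*$, no $\gap_\e$ vanishes, and
\[
\min(r/10,\,d_\e/2)\le R_\e\le d_\e/2 .
\]
Moreover, assertion (ii) of Theorem \ref{main} holds on $[0,\e_*)$.
\end{proposition}

\begin{proof}
Let $\e_1$ be the first zero of some $\gap_\e$, or $\e_*$ if there is none. For $\e<\e_1$ we construct a cone structure with holonomy $\hol_\e$, by patching local developing maps as in the Ehresmann--Thurston principle. We regard a developing map as a section of the flat $\mathbb R^{3,1}$-bundle over $M-\gamma$, with values in the hyperboloid.

\emph{The cover.} Let $x$ range over the midpoints of the crossings. By sparseness the balls $B(x,4s)$ are disjoint, and they embed in $M$. In the shell $B(x,4s)-B(x,s/3)$ the two lifts are at distance at least $cs\theta$, which is much larger than $r$. Cover $M$ by the \emph{large} balls $B(x,3s)$, and by \emph{small} balls of radius $r$ centered on an $r/2$-net of the complement of the $B(x,2s)$. Each small ball meets at most one lift. The cover has bounded multiplicity and carries a partition of unity $\chi_i$ with $|d\chi_i|\le C/r$.

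In each ball fix a generic point $a$; in a large ball take the one used to define $\lambda_\e,\mu_\e$. Identify the fiber over $a$ with $\mathbb R^{3,1}$ by means of $\nu_a$. A section over the ball is then a multivalued map. We only use the branches reached from $a$ along at most two segments. By Lemma \ref{holo}, the resulting frames on overlapping balls differ by $1+O(\eta)$.

\emph{The local maps.} Given a half-plane $\{\vartheta=0\}$ bounded by a line $\lambda$, define in cylindrical coordinates
\[
T_\lambda(z,\varrho,\vartheta)=(z,\varrho,\vartheta-\e k(\vartheta)),
\]
where $k$ is a fixed smooth function with $k(\vartheta+2\pi)=k(\vartheta)+1$ and $k=0$ on $[\pi/4,7\pi/4]$. This is a developing map for a cone angle $2\pi-\e$ along $\lambda$. It has a branch equal to the identity outside the sector $|\vartheta|\le\pi/4$.

On a small ball missing $\Lambda$, let $D_i$ be the inclusion. On a small ball meeting $\lambda$, let $D_i=h_\lambda T_\lambda$. Here $h_\lambda=1+O(\eta)$ is an isometry, continuous in $\e$, which sends $\lambda$ to its developed image.

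On a large ball, the lines $\lambda_\e$ and $\mu_\e$ are disjoint because $\e<\e_1$. Use the half-planes which prolong their common perpendicular outwards. The two sectors lie on opposite sides of the bisecting plane of that perpendicular. So $T_{\lambda_\e}$ and $T_{\mu_\e}$ together define the developing map $T$ of a cone-manifold $Z_\e$, which is $\HH$ with two disjoint wedges removed.

On the shell, define an embedding $\Psi_\e$ equal to $h_\lambda$ and $h_\mu$ within $10r$ of $\lambda$ and $\mu$, and equal to the identity beyond distance $20r$. With a cutoff function, $\Psi_\e$ is $O(\eta)$-close to the identity and its derivative is $O(\eta/r)$-close. The maps $h_\lambda,h_\mu$ also give an isotopy of $\lambda\cup\mu$. By isotopy extension, $\Psi_\e$ extends from $B(x,4s)-B(x,s/2)$ over the whole ball, continuously in $\e$, carrying $\lambda,\mu$ into $\lambda_\e,\mu_\e$, and with $\Psi_0$ the inclusion. Put $D_i=T\Psi_\e$.

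The fundamental group of the ball minus the two lines is free on the two meridians with tails along the common perpendicular. Thus $D_i$ has the required holonomy. As $\e$ varies the two half-planes turn only by $O(\eta/\theta)$, so the points outside $B(x,s)$ do not wind around the axes. Consequently, outside $B(x,s)$, the branches of $D_i$ under consideration satisfy the same estimates as $\Psi_\e$.

\emph{Patching.} Let $D$ be the radial projection of $\sum\chi_iD_i$ to the hyperboloid. On $B(x,3s/2)$ it equals $T\Psi_\e$. Outside the balls $B(x,s)$ the $D_i$ differ by $O(\eta)$, so the derivative of $D$ is an isometry up to $O(\eta/r)=o(1)$. Hence $D$ is an immersion of $M-\gamma$.

Near a point of $\gamma$ where patching occurs, split $\mathbb R^{3,1}=\mathbb R^{1,1}\oplus\mathbb C$ along the developed axis. Each $D_i$ present has the form
\[
\big(\cosh\varrho\;e(z+z_i),\ \sinh\varrho\;e^{\sqrt{-1}(1-\e/2\pi)\vartheta}w_i(\vartheta)\big),
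\]
where $e(z)=(\cosh z,\sinh z)$, $z_i=O(\eta)$, and $w_i$ is periodic and $C^1$-close to $1$. In cylindrical coordinates, $D$ therefore extends to a local diffeomorphism up to $\varrho=0$. There its first coordinate is independent of $\vartheta$, and its angular coordinate increases by $2\pi-\e$ over one turn. So the completion has a cone singularity of angle $2\pi-\e$ along $\gamma$.

The construction is continuous in $\e$ and gives $M$ at $\e=0$. By Theorem \ref{HK}(i), it gives $M_\e$.

\emph{Conclusion.} Outside the balls $B(x,s)$ the metrics of $M_\e$ and $M$ are $(1+o(1))$-bi-Lipschitz. There are $O(\ell^2)$ such balls in $M$. Each has volume $O(s^3)$ in $M_\e$, and its singular arcs keep their lengths. This proves the bounds on length and volume, and the absence of collapse.

The number $2R_\e$ is the length of the shortest geodesic arc perpendicular to $\gamma$ at both ends. The common perpendicular of $\lambda_\e,\mu_\e$ lies in $\Psi_\e(B(x,s))$, so $2R_\e\le d_\e$. Conversely, consider such an arc of length less than $r/5$. If it meets some $B(x,6s/5)$, it lies in the model $Z_\e$, and has length at least $d_\e$. Otherwise it lies in a ball meeting a single lift. It then develops to a segment perpendicular to one line at both ends, which is impossible.

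Finally, if $\e_1<\e_*$, then \eqref{gapdist} gives $R_\e\to0$ as $\e\to\e_1$. This contradicts $R_{\e_1}>0$.
\end{proof}

\subsubsection{Variation of the gaps}

A unit vector $u$ at $a$ is \emph{generic} if consecutive points $a_k=\exp_a(ku/2)$, $k\in\mathbb Z$, span generic segments. Almost every $u$ is generic. Let $u^\pm$ be the endpoints of its line. For an arbitrary cochain $q$, let $Y(u)\in\g$ be the derivative of $X_u$ when these endpoints move with velocities
\[
\sum_{k\ge0}q(a_{\pm k},a_{\pm(k+1)})(u^\pm).
\]
In the visual metric at $a$, the $k$-th term is $O(e^{-k/2}\|q\|)$. Note that $\langle Y(u),X_u\rangle=0$.

A \emph{generic pair} $\mathbf c=(u,u')$ consists of generic vectors whose feet $a,a'$ span a generic segment of length at most $1/4$. We define
\[
V(\mathbf c;q)=\im\Big(\langle Y(u),X_{u'}\rangle+\big\langle X_u,\,Y(u')+[q(a,a'),X_{u'}]\big\rangle\Big).
\]
This is linear in $q$, and
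\begin{equation}\label{V}
|V(\mathbf c;q)|\le C\|q\|,\qquad V(\mathbf c;df)=0,\qquad|V(\mathbf c;p)|\le C\,d(a,a').
\end{equation}
Indeed, for $q=df$ the sums telescope and $Y(u)=-[f(a),X_u]$, so the second relation follows from the invariance of $\langle\,,\rangle$. For $q=p$ we have $Y=0$, because a translation fixes the ends of its axis.

Let $q$ be the cochain of Lemma \ref{holo}. Apply \eqref{endpoint} to the four ends of a crossing, and compare the frames at $a$ and $a'$ by $P([a,a'])$. For every generic pair $\mathbf c$ sufficiently close to the position of the crossing, we get
\begin{equation}\label{first}
\gap_\e-\gap_0=V(\mathbf c;q)+O(\eta^2).
\end{equation}
Here we use that the points $a_k$ defined by $\mathbf c$ may serve in \eqref{endpoint} for $|k|\le n$, with $n$ as large as we wish, and that the tails are $O(e^{-n/2}\eta)$.

\begin{lemma}\label{cont}
There is an increasing function $\varpi$, independent of $\gamma$ and tending to $0$ at $0$, with the following property. Suppose that a cochain satisfies $\|q\|\le B$ and $|dq(\Delta)|\le B(|\Delta|+1/\ell)^{1/10}$ for all generic $\Delta$. Then
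\[
|V(\mathbf c;q)-V(\mathbf c^*;q)|\le B\,\varpi(\rho+1/\ell)
\]
for all generic pairs $\mathbf c,\mathbf c^*$ at distance at most $\rho$.
\end{lemma}

\begin{proof}
By comparing both pairs with a third, we may assume that all segments below are generic. Let $u,u^*$ be corresponding vectors. Fix $n$ and let $\rho$ be small. The ladder between their first $n$ steps gives
\begin{equation}\label{ladder}
\sum_{k<n}q(a_k,a_{k+1})=q(a,a^*)+\sum_{k<n}q(a^*_k,a^*_{k+1})+q(a_n^*,a_n)+\sum_\Delta dq(\Delta).
\end{equation}
The last sum has $2n$ triangles, each with $|\Delta|\le C_n\rho$. Evaluate at $u^+$. The term $q(a_n^*,a_n)$ and the tails of the two series contribute $O(Be^{-n/2})$. Changing the point of evaluation to $u^{*+}$ costs at most $C_nB\rho$. The same applies at $u^-$. Hence
\[
\big|Y(u)-Y(u^*)-[q(a,a^*),X_{u^*}]\big|\le B\big(Ce^{-n/2}+C_n(\rho+1/\ell)^{1/10}\big).
\]
There is a similar formula for $u'$. Two more thin triangles compare $q(a,a')+q(a',a'^*)$ with $q(a,a^*)+q(a^*,a'^*)$. After substitution in $V$, the terms in $q(a,a^*)$ cancel by invariance. As $n$ is arbitrary, the lemma follows.
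\end{proof}

It remains to see that $V$ cannot be small at every cross.

\begin{lemma}\label{weave}
There are a compact set $\mathcal C$ of crosses and a smooth function $F$ on $T^1M$, depending only on $M$, with the following properties. The integral of $F$ over some closed geodesic is nonzero, and the cochain $q$ of Lemma \ref{holo} satisfies
\[
\sup_{\mathbf c\in\mathcal C\ \mathrm{generic}}|V(\mathbf c;q)|\ge c\,\e\Big|\int_\gamma F\Big|-C\eta^2 .
\]
\end{lemma}

\begin{proof}
\emph{The identity.} Consider a configuration $\mathcal W$ of four oriented lines $X_1,\dots,X_4$ in a plane $\Pi$, meeting pairwise at six distinct points $a_{ij}$ of a ball of radius $1/10$. Let $\mathbf c_{ij}$ be the six crosses. The rotations about lines of $\Pi$ span a real space of dimension $3$, and any three of the $X_i$ are independent. So $\sum t_iX_i=0$ with real coefficients $t_i\ne0$.

Assume that all vectors and segments below are generic. This holds for almost every translate $h\mathcal W$, $h\in G$. Write $Y_i(a)$ for the value of $Y$ on the tangent vector of $X_i$ at $a$. Apply \eqref{ladder} to two nearby points $a,b$ of the same line. Its triangles are degenerate, so $J=0$ and $dq=O(\eta^2)$ on them. Their contributions at the endpoints decay exponentially, and therefore
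\[
Y_i(a)=Y_i(b)+[q(a,b),X_i]+O(\eta^2).
\]
Put $b=b_1=b_2=a_{12}$, $b_3=b_4=a_{34}$ and $\Delta_{ij}=(a_{ij},b_i,b)$. With $Z_i=Y_i(b_i)+[q(b,b_i),X_i]$, we obtain
\[
Y_i(a_{ij})=Z_i+[q(a_{ij},b),X_i]+[dq(\Delta_{ij}),X_i]+O(\eta^2).
\]
Insert this in
\[
\sum_{i<j}t_it_jV(\mathbf c_{ij};q)=\sum_{i\ne j}t_it_j\im\langle Y_i(a_{ij}),X_j\rangle .
\]
The $Z_i$ disappear, because $\sum_{j\ne i}t_jX_j=-t_iX_i$ and $\langle Z_i,X_i\rangle=0$. The terms in $q(a_{ij},b)$ for $(i,j)$ and $(j,i)$ cancel. Only four of the $\Delta_{ij}$ have distinct vertices. By Lemma \ref{holo},
\begin{equation}\label{identity}
\sum_{i<j}t_it_jV(\mathbf c_{ij};q)=-\e\sum_{\lambda\subset\Lambda}E_{\mathcal W}(\lambda)+O(\eta^2),
\end{equation}
where
\[
E_{\mathcal W}(\lambda)=\sum_{i=3,4}\ \sum_{j=1,2}t_it_j\,\lk(\partial\Delta_{ij},\lambda)\,\im\langle X_\lambda,[X_i,X_j]\rangle .
\]

\emph{Nontriviality.} The function $E_{\mathcal W}$ is bounded on the space of oriented lines, and vanishes on lines missing the four triangles. These triangles are nondegenerate and share the base $[a_{34},a_{12}]$. An apex $a_{ij}$ farthest from the line of this base lies in none of the other three triangles. Take $y\ne a_{ij}$ in the interior of $\Delta_{ij}$, close to that apex.

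The field $[X_i,X_j]$ is a nonzero rotation about the normal to $\Pi$ at $a_{ij}$, so it does not vanish at $y$. For $u\in T^1_y\HH$, the number $\im\langle X_u,[X_i,X_j]\rangle$ is, up to sign, the component of this field along $u$. Hence $E_{\mathcal W}$ is continuous and nonzero on an open set of lines.

\emph{Averaging.} Fix a closed geodesic $\gamma_0$, and a ball centered on a lift $\lambda_0$ of $\gamma_0$ which meets no other lift. Choose $\mathcal W$ very small, and move it so that its triangles lie in this ball and $\lambda_0$ belongs to that open set. Let $\chi\ge0$ be a smooth function on $G$ with integral $1$ and very small support around the identity. Then
\[
\Phi(\lambda)=\int_G\chi(h)E_{h\mathcal W}(\lambda)\,dh=\int_G\chi(h)E_{\mathcal W}(h^{-1}\lambda)\,dh
\]
is smooth and compactly supported, and its sum over the lifts of $\gamma_0$ is nonzero.

Multiply $\Phi$ by a smooth function on $T^1\HH$ with integral $1$ along each line, supported near the point of that line closest to a fixed origin, and sum over $\Gamma$. This gives a smooth $F$ on $T^1M$ with $\int_\gamma F=\sum_{\lambda\subset\Lambda}\Phi(\lambda)$ for every closed geodesic $\gamma$. Let $\mathcal C$ consist of the $h\mathbf c_{ij}$ with $h\in\operatorname{supp}\chi$. Averaging \eqref{identity} against $\chi$ proves the lemma.
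\end{proof}

\subsection{Proof of Theorem \ref{main}}

It suffices to prove the theorem for the sets $\mathcal G_L$, since the geodesics of bounded length form a negligible proportion. Take $\mathcal C$ and $F$ from Lemma \ref{weave}. By Lemmas \ref{disc} and \ref{sparse} and by \eqref{clt}, there are $K,\kappa>0$ such that, for large $L$, the following hold with probability at least $1-\beta/2$:
\begin{itemize}
\item $\gamma$ is sparse and satisfies the inequality of Lemma \ref{disc};
\item every crossing has $|\gap_0|\ge\kappa\ell^{-2}$;
\item $|\int_\gamma F|\ge\kappa\sqrt\ell$.
\end{itemize}

Fix such a $\gamma$, let $0<\e<\e_*$, and let $q$ be the cochain of Lemma \ref{holo}. Then
\[
d(q+\e\ell p)=-\e(J-\ell\,dp)+O(\eta^2),\qquad\eta^2\le\eta r=\e\sqrt\ell\cdot\ell^{-0.95}.
\]
By Lemma \ref{weil}, some cochain $q'=q+\e\ell p+df$ satisfies the hypotheses of Lemma \ref{cont} with $B=C_1K\e\sqrt\ell$. By \eqref{V} and \eqref{first}, every crossing satisfies
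\begin{equation}\label{final}
\gap_\e-\gap_0=V(\mathbf c;q')+O\big(\e\sqrt\ell\cdot\ell^{-0.95}\big)
\end{equation}
for all generic $\mathbf c$ sufficiently close to its position.

\subsubsection{The lower bound}

By \eqref{V} and \eqref{final}, $|\gap_\e-\gap_0|\le C_2K\e\sqrt\ell$. Suppose that $\e(\gamma)\le\kappa\ell^{-5/2}/(2C_2K)$. Then $\e_*=\e(\gamma)$, and $|\gap_\e|\ge\kappa\ell^{-2}/2$ for all crossings and all $\e<\e(\gamma)$. By \eqref{gapdist} and Proposition \ref{real}, the normal injectivity radius is bounded below and the volume is bounded above. Theorem \ref{HK} extends the deformation beyond $\e(\gamma)$, a contradiction.

\subsubsection{The upper bound}

For a cross, \eqref{V} gives $V(\mathbf c;q')=V(\mathbf c;q)$. So Lemma \ref{weave} provides $\kappa'>0$, depending only on $M$ and $\kappa$, such that for each $\e\in(0,\e_*)$ some generic $\mathbf c_\e\in\mathcal C$ has
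\[
|V(\mathbf c_\e;q')|\ge3\kappa'\e\sqrt\ell .
\]
Choose $\rho$ with $C_1K\varpi(3\rho)\le\kappa'$. Let $K'$ be given by Lemma \ref{many} for $\mathcal C$, $\rho$ and $\beta/2$. After discarding a further proportion $\beta/2$ of the geodesics, we may assume that $\gamma$ satisfies its conclusion.

Put $\e=(2K'/\kappa')\,\ell^{-5/2}$, and suppose that $\e<\e(\gamma)$. Then $\e<\e_*$ for large $\ell$. Let $\sigma$ be the sign of $V(\mathbf c_\e;q')$. There is a crossing within $\rho$ of $\mathbf c_\e$ with
\[
-K'\ell^{-2}\le\sigma\gap_0<0 .
\]
By Lemma \ref{cont} and \eqref{final}, it satisfies
\[
\sigma(\gap_\e-\gap_0)\ge\kappa'\e\sqrt\ell=2K'\ell^{-2}.
\]
Its gap therefore vanishes somewhere in $(0,\e)$, contradicting Proposition \ref{real}. This proves (i).

\subsubsection{The degeneration}

We now know that $\e_*=\e(\gamma)$, so Proposition \ref{real} gives (ii). If (iii) failed, Theorem \ref{HK} would extend the maximal deformation. This completes the proof. \qed

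\medskip
There are finitely many crossings modulo $\Gamma$. Proposition \ref{real} thus shows more precisely that, along a sequence $\e_i\to\e(\gamma)$, the two strands of one fixed crossing come together while remaining transverse.

\section{Applications}

\subsection{Proof of Corollary \ref{cor}}

Since $\beta$ is arbitrary in Theorem \ref{main}, the simple closed geodesics with $\e(\gamma)<2\pi$ have density one. For them Question \ref{Q} has a negative answer.

Suppose that, for such a $\gamma$, the path issued from the complete structure reaches the angle $2\pi$. It ends at a smooth hyperbolic metric on $M$ in which $\gamma$ is a geodesic. Mostow rigidity gives an isometry from this metric to the original one, homotopic to the identity. This isometry preserves $\gamma$, because a free homotopy class contains only one closed geodesic. Transporting the path by the isometry and reversing it gives $\e(\gamma)=2\pi$, a contradiction. \qed

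\subsection{Deformations with bounded singular length}

In \cite{Bar} a bound on the length of the singularity is assumed in order to exclude collapse. Theorem \ref{main} shows that this assumption is almost always satisfied, and that it does not prevent degeneration at angles arbitrarily near $2\pi$.

\begin{corollary}
Let $M$ be a closed orientable hyperbolic $3$-manifold and let $\alpha<2\pi$. For a set of closed geodesics $\gamma$ of density one, the maximal deformation has bounded singular length, does not collapse, and ends by a self-intersection of $\gamma$ at an angle greater than $\alpha$.
\end{corollary}

\begin{proof}
For each $\beta$, the bound $A\ell^{-5/2}$ of Theorem \ref{main} is less than $2\pi-\alpha$ for all but finitely many geodesics. The exceptions therefore have upper density at most $\beta$, and $\beta$ is arbitrary.
\end{proof}

Our arguments concern long geodesics. They do not decide whether every $M$ contains at least one geodesic for which Thurston's deformation exists.

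\end{document}
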